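# Nested Hilbert schemes, Whittaker sums and quantum invariants of algebraic links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maulik proved that Euler characteristics of framed stable pairs compute the colored HOMFLY polynomial of the link of a planar curve singularity. We extend this theorem to every simple Lie algebra, and to point counts and Hodge–Deligne polynomials. For arbitrary colors, we show that the refined quantum invariant of the link is a Whittaker sum over principal bundles on the punctured plane. For $\mathfrak{sl}_N$, this sum counts $N$-tuples of ideals nested along the curve, without signs or weights. A refined form of Maulik's theorem follows as $N\to\infty$. The proof matches a blowup identity for principal bundles with Cherednik's Macdonald–Mehta identity.

## 1. Introduction

Maulik [Ma] proved that the colored HOMFLY polynomial of an algebraic link is a generating function for Euler characteristics of framed stable pairs. This settled conjectures of Oblomkov–Shende [OS] and Diaconescu–Hua–Soibelman [DHS]. In this paper we remove both the restriction to type A and the restriction to Euler characteristics.

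Throughout, $k$ is a finite field or $\mathbb C$. For a constructible set $X$, the symbol $[X]$ denotes its number of points in the first case and its Hodge–Deligne polynomial in the second. We put $\mathbb L=[\mathbb A^1]$ and $(z;q)=\prod_{i\ge0}(1-zq^i)$. The symbol $\doteq$ means equality up to a monomial in fractional powers of $q$ and $\mathbb L$.

### 1.1 Nested Hilbert schemes

Let $\mathcal O=k[[x,y]]$, and let $C$ be a reduced curve germ with irreducible components $C_i=\{f_i=0\}$. Over a finite field these need not be geometrically irreducible. Fix $N\ge2$ and label each $C_i$ by a partition $\mu_i$ with at most $N$ parts. We record this data as $D=\sum\mu_iC_i$, and set
$$g_j=\prod_i f_i^{\,\mu_i^{(j)}-\mu_i^{(j+1)}},\qquad 1\le j<N .$$
Let $\mathcal N^n(D)$ be the projective variety of tuples of ideals $I_1,\dots,I_N\subset\mathcal O$ such that
$$g_jI_{j+1}\subset I_j,\qquad \sum_j\dim\mathcal O/I_j=n .$$
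These are punctual versions of the nested Hilbert schemes of points and curves of [GSY].

On the link side, let $\mathsf J_{\mathfrak{sl}_N}(D)$ be the unreduced DAHA–Jones invariant, given by the cabling construction of Cherednik and Danilenko [CD]. We define it in Section 4. It depends on two variables $q,t$, and at $q=t$ it is the Reshetikhin–Turaev invariant of the colored link.

**Theorem 1.1.** *With $q=\mathbb Lt$,*
$$\sum_n[\mathcal N^n(D)]\,t^n\ \doteq\ \frac{\mathsf J_{\mathfrak{sl}_N}(D)}{\prod_{j=1}^N(t^j;q)} .$$

The monomial is determined by the fact that the left side has constant term $1$. Over $\mathbb C$, it follows that $[\mathcal N^n(D)]$ is a polynomial in $\mathbb L$.

For $N=2$, the colored Jones polynomial is thus computed by the Euler characteristics of the varieties $\{gI_2\subset I_1\}$. For example, the cusp $g=y^2-x^3$ has $\mathsf J\doteq(1+t)(1+qt-qt^2)$, and the series begins
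$$1+2t+(3+2\mathbb L)t^2+(4+4\mathbb L+\mathbb L^2)t^3+(5+6\mathbb L+5\mathbb L^2+\mathbb L^3)t^4+\cdots .$$

### 1.2 Whittaker sums

Let $G$ be a split adjoint simple group with Borel subgroup $B=TU$. Let $\check{\mathfrak g}$ be the Langlands dual Lie algebra, with root system $R$ and simple roots $\alpha_j$. Its weight lattice $\Lambda$ is the cocharacter lattice of $T$.

We normalize the inner product so that short roots in $R$ have square length $2$. The roots of $G$ are then $\alpha^\vee=2\alpha/(\alpha,\alpha)$. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive $\alpha$ and $\alpha^\vee$. The dual Coxeter number $h$ of $G$ satisfies
$$\sum_{\alpha>0}(\beta,\alpha^\vee)^2=h\,(\beta,\beta).\tag{1.1}$$

A *colored curve* is a sum $D=\sum\mu_iC_i$ with dominant weights $\mu_i\in\Lambda_+$. It determines the functions $g_j=\prod_i f_i^{(\mu_i,\alpha_j^\vee)}$.

Put $\mathfrak n=x^{-1}y^{-1}k[x^{-1},y^{-1}]$. Let $U(\mathfrak n)$ be the group of points $\xi$ of $U$ whose root coordinates lie in $\mathfrak n$, and write $\xi_j$ for the simple root coordinates. We view $\xi$ as a transition function between the charts $x\neq0$ and $y\ne0$ of the punctured spectrum $S^\circ$ of $\mathcal O$.

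Order a Chevalley basis of $\operatorname{Lie}G$ by decreasing height. The adjoint bundle of $\xi$ then has a full flag of subbundles $\mathcal V_l$ with trivial quotients. The image $I_l(\xi)$ of $H^0(\mathcal V_l)$ in $H^0(\mathcal V_l/\mathcal V_{l-1})=\mathcal O$ has finite colength, because $S^\circ$ is quasi-affine. The local second Chern number of $\xi$ is
$$c(\xi)=\frac1{2h}\sum_l\dim\mathcal O/I_l(\xi).$$
Write $\operatorname{Res}$ for the coefficient of $x^{-1}y^{-1}$. The sets
$$\mathcal X_n^b(D)=\Big\{\xi\in U(\mathfrak n):\ c(\xi)=n,\ \ \sum_j\operatorname{Res}(g_j\xi_j)=b\Big\}$$
are constructible of finite type by Lemma 2.1. We define
$$\mathsf{Wh}(D)=\sum_n\big([\mathcal X^0_n(D)]-[\mathcal X_n^1(D)]\big)\,(q\mathbb L^{-h})^n .$$
Over a finite field this is an exponential sum, a two-dimensional analogue of the Jacquet integral in the Casselman–Shalika formula. Our main result is the following.

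**Theorem 1.2.** *For every $G$ and every colored curve $D$,*
$$\mathsf{Wh}(D)\ \doteq\ \mathsf J_{\check{\mathfrak g}}(D)\cdot\mathsf{Wh}(\emptyset).$$
*Over $\mathbb C$, the Reshetikhin–Turaev invariant of the colored link satisfies*
$$1-\sum_n\chi_{\rm top}\big(\mathcal X^1_n(D)\big)\,q^n\ \doteq\ \mathrm{RT}_{\check{\mathfrak g}}(\mathcal L_C,\vec\mu)\prod_{\alpha>0}\big(1-q^{(\alpha,\rho)}\big).$$

Here the quantum group is normalized so that the twist on the module of highest weight $\lambda$ is $q^{-(\lambda,\lambda+2\rho)/2}$.

### 1.3 Framed stable pairs

Let $k=\mathbb C$ and let the $\mu_i$ be partitions. Put $\gamma=\sum_i\operatorname{mult}(C_i)\,\mu_i$. We use the flopped conifold $Y_-$ of [Ma, §2], which is the canonical bundle of the blowup of $\mathbb C^2$. Its stable pairs are framed by the proper transform of $C_{\vec\mu}$, and $\mathbb C^*$ acts on them by scaling the fibers.

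A fixed pair thickens the exceptional curve according to a partition $\lambda$. Let $\mathcal P_{\lambda,n}$ be the fixed locus with given $\lambda$ and with holomorphic Euler characteristic $n$, normalized as in [Ma]. Put
$$e(\lambda)=\sum_j\left(\binom{\lambda_j+1}2-\lambda_j\gamma_j\right).$$
Let $\mathsf P(D;q,t,\mathsf a)$ be the unreduced DAHA superpolynomial, defined in Section 6.5. Up to a monomial, it specializes to $\mathsf J_{\mathfrak{sl}_N}(D)$ at $\mathsf a=t^N$.

**Corollary 1.3.** *With $q=\mathbb Lt$,*
$$\sum_{\lambda,n}Q^{|\lambda|}t^n\,\mathbb L^{e(\lambda)}[\mathcal P_{\lambda,n}]\ \doteq\ Q^{|\gamma|}\,\mathsf P(D;q,t,-Q^{-1})\prod_{i\ge1,\ j\ge0}(1+Qq^it^j).$$

At $\mathbb L=1$ the left side is the series of Euler characteristics of framed stable pairs on $Y_-$, and $\mathsf P$ is the colored HOMFLY polynomial. The flop identity [Ma, §2.1] turns this case into [Ma, Theorem 1.2]. The transposed colors there correspond to inverting the quantum parameter.

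### 1.4 Strategy and outline

From [Ma] we take the plan of matching two blowup identities and inducting along an embedded resolution. Our geometric identity comes from counting principal bundles on a blowup in two ways. The idea that such counts contain a universal blowup factor is due to Yoshioka [Yo], and to Kapranov [Ka] for general $G$. Sums of this kind without a character appear in [BFK].

We have no topological vertex to evaluate the node. Instead we show that the blowup identity determines its value, in the spirit of the recursion of Nakajima–Yoshioka [NY].

Cherednik and Danilenko [CD] expected their invariants to refine Maulik's theorem. Several refined counts are known in type A. Kivinen–Tsai [KT] count points of affine Springer fibers. Oblomkov [Ob] uses elliptic Hall operators to compute motives of lattices in powers of the normalization of a single branch, leaving Hilbert schemes aside. Thickened nodes are studied in [Lu, HJO], and virtual invariants of nested Hilbert schemes are related to framed sheaves in [AKL].

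Section 2 proves the geometric blowup identity. Sections 3 and 4 recall Macdonald theory and define the link invariants. Section 5 gives the blowup identity for links, and Section 6 proves the results above.

### 1.5 Further directions

Theorem 1.2 resembles Witten's proposal [Wi], which obtains knot invariants by counting solutions of gauge-theoretic equations for the dual group by instanton number. One may ask whether the cohomology underlying $\mathsf{Wh}(D)$ is related to link homology. We prove nothing about individual cohomology groups. The analogous conjecture of [ORS] for Hilbert schemes has a recently announced counterexample [X].

## 2. Blowup identity

In this section we express $\mathsf{Wh}(D)$ through the Whittaker sums at the points of the exceptional curve.

### 2.1 Setup

**Lemma 2.1.** *Suppose that $2h\,c(\xi)\le d$, where $d$ is an integer. Then the $(i,j)$ entry of the unitriangular matrix $\operatorname{Ad}\xi$ has a pole of order at most $d(j-i)$ in each of $x$ and $y$. The loci $c(\xi)=n$ are constructible subsets of affine spaces over $\mathbb Z$, and $c(\xi)=0$ only for $\xi=1$.*

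*Proof.* Write $\xi$ for $\operatorname{Ad}\xi$. Each $I_l(\xi)$ contains $x^d$. Lift these elements to sections and divide by $x^d$. This gives unitriangular matrices with $A=\xi A'$, where $A$ has entries in $\mathcal O[1/x]$ and $A'$ has entries in $x^{-d}\mathcal O[1/y]$. Projecting to $\mathfrak n$ along $\mathcal O[1/x]+\mathcal O[1/y]$, we get
$$\xi_{ij}=-\operatorname{pr}_{\mathfrak n}\Big(A'_{ij}+\sum_{i<l<j}\xi_{il}A'_{lj}\Big).$$
The bound in $x$ follows by induction on $j-i$. The same argument bounds the poles of $\xi^{-1}$ in $y$, and the matrices satisfying that bound form a group.

Since $\operatorname{Ad}$ is a closed immersion, the root coordinates also have bounded poles, and $d=0$ forces $\xi=1$.

Finally, take a family of $\xi$ over an integral base. On the generic fiber the $\mathcal V_l$ extend to vector bundles on $\mathbb A^2$. After shrinking the base, these extensions exist in the family and the quotients $\mathcal O/I_l$ are flat. Constructibility follows by noetherian induction. ∎

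For the rest of this section $k$ is finite. Let $\psi$ be a nontrivial additive character of $k$, and put $s=q\mathbb L^{-h}$. Conjugation by $\rho(z)$, for $z\in k^\times$, preserves $c$ and multiplies every $\xi_j$ by $z$. Hence
$$\mathsf{Wh}(D)=\sum_{\xi\in U(\mathfrak n)}\psi_g(\xi)\,s^{c(\xi)},\qquad \psi_g(\xi)=\psi\Big(\sum_j\operatorname{Res}g_j\xi_j\Big).\tag{2.1}$$
Let $\mathsf{Wh}_\infty$ be the same sum with all $g_j=0$, and put $\overline{\mathsf{Wh}}=\mathsf{Wh}/\mathsf{Wh}_\infty$. All these series have constant term $1$.

We need a description of (2.1) without coordinates. Ordering the roots by decreasing height gives a $T$-stable central series of $U$, whose steps are central extensions $1\to\mathbb G_a\to U'\to U''\to1$. For a function $\varphi$ on $H^1(S^\circ,U')$, define its average on $H^1(S^\circ,U'')$ by
$$\bar\varphi(\bar\xi)=\sum_{e\in H^1(S^\circ,\mathcal O)}\varphi(e\cdot\xi),$$
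where $\xi$ is any lift of $\bar\xi$. Starting from $U$ and iterating gives a number $\int\varphi$.

The map $U'(\mathfrak n)\to U''(\mathfrak n)$ is a central extension by $\mathfrak n=H^1(S^\circ,\mathcal O)$. By induction, every $U$-torsor comes from $U(\mathfrak n)$, and
$$\int\varphi=\sum_{\xi\in U(\mathfrak n)}\varphi(\xi).$$
We only use functions for which this sum is finite in each degree in $q$.

The integral and the function $c$ are intrinsic and invariant under $T(\mathcal O)$. The residue of a two-form is also intrinsic. Since $G$ is adjoint, $T(\mathcal O)$ rescales the forms $g_j\,dx\,dy$ by arbitrary units. So $\mathsf{Wh}(D)$ is independent of the coordinates and of the equations $f_i$.

Now blow up the origin. Let $E$ be the exceptional curve and $D'$ the proper transform of $D$. Put
$$\gamma_D=\sum_i\operatorname{mult}(C_i)\mu_i,\qquad w(\beta)=q^{(\beta,\beta)/2}\,\mathbb L^{(\beta,\rho^\vee)},\qquad\Theta=\sum_{\beta\in\Lambda}w(\beta).$$
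For a closed point $p\in E$, a subscript $p$ indicates the series of the germ at $p$, formed over $k(p)$ and with $q^{\deg p}$ in place of $q$.

**Proposition 2.2.** *We have*
$$\Theta\cdot\overline{\mathsf{Wh}}(D)=\sum_{\nu\in\Lambda_+}w(\nu-\gamma_D-\rho)\prod_{p\in E}\overline{\mathsf{Wh}}_p(D'+\nu E).$$

### 2.2 Compact geometry

We pass to a projective surface so that automorphism groups become finite. Let $X$ be a smooth projective surface, $\Sigma$ a finite set of closed points, and $X^\circ=X\setminus\Sigma$. Write $S_p^\circ$ for the punctured formal neighborhood of $p$.

A $T$-torsor $\mathcal T$ on $X$ twists $U$ into a group scheme $U_{\mathcal T}$, whose root subgroups are line bundles $\mathcal L_\alpha$. Assume that $H^2(X,\mathcal L_\alpha)=0$ for all $\alpha>0$. For $\mathcal L=\mathcal L_\alpha$, local cohomology gives $H^0(X^\circ,\mathcal L)=H^0(X,\mathcal L)$, $H^2(X^\circ,\mathcal L)=0$, and an exact sequence
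$$0\to H^1(X,\mathcal L)\to H^1(X^\circ,\mathcal L)\to\bigoplus_{p\in\Sigma}H^1(S_p^\circ,\mathcal L)\to0.\tag{2.2}$$

**Lemma 2.3.** *Let $\varphi_p$ be functions on $H^1(S_p^\circ,U_{\mathcal T})$ as above. Let $\varepsilon$ be a character of $\bigoplus_jH^1(X^\circ,\mathcal L_{\alpha_j})$. Consider*
$$\sum_{\xi\in H^1(X^\circ,U_{\mathcal T})}\frac{\varepsilon(\xi)}{|\operatorname{Aut}\xi|}\prod_{p\in\Sigma}\varphi_p(\xi).$$
*This sum vanishes if $\varepsilon$ is nontrivial on $\bigoplus_jH^1(X,\mathcal L_{\alpha_j})$. Otherwise $\varepsilon$ is a product of local characters $\varepsilon_p$, and the sum equals*
$$\mathbb L^{-\sum_{\alpha>0}\chi(X,\mathcal L_\alpha)}\prod_{p\in\Sigma}\int\varepsilon_p\varphi_p .$$

*Proof.* Consider one step $1\to\mathcal L\to U'\to U''\to1$ of the twisted central series. Every $U''$-torsor $\bar\xi$ on $X^\circ$ lifts. A choice of lift $\xi$ identifies the groupoid of lifts with the groupoid of $\mathcal L$-torsors. By (2.2), the sum of $\prod\varphi_p$ over this groupoid is
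$$\frac1{|H^0(X,\mathcal L)|}\sum_{e\in H^1(X^\circ,\mathcal L)}\prod_p\varphi_p(e\cdot\xi)=\mathbb L^{-\chi(X,\mathcal L)}\prod_p\bar\varphi_p(\bar\xi).$$
We remove the non-simple roots one at a time in this way, which does not affect $\varepsilon$. There remains a sum over $\bigoplus_jH^1(X^\circ,\mathcal L_{\alpha_j})$ of $\varepsilon$ times a function of the local classes. Both assertions now follow from (2.2). ∎

### 2.3 Proof of Proposition 2.2

Let $X=\mathbb P^2$, and let $\pi:\hat X\to X$ be the blowup at the origin $o$. We use the fact that a $G$-torsor on a regular surface extends uniquely across finitely many points [CTS, Théorème 6.13].

Consider the groupoid of pairs $(\xi,\hat{\mathcal E})$. Here $\xi$ is a $U$-torsor on $X\setminus o=\hat X\setminus E$, and $\hat{\mathcal E}$ is an extension of the induced $G$-torsor to $\hat X$. Put
$$\hat c=\frac{\dim G-\chi(\hat X,\operatorname{ad}\hat{\mathcal E})}{2h},\qquad \Xi(g)=\mathbb L^{\dim U}\sum_{(\xi,\hat{\mathcal E})}\frac{\psi_g(\xi)\,s^{\hat c}}{|\operatorname{Aut}(\xi,\hat{\mathcal E})|}.$$
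We evaluate $\Xi(g)$ in two ways. For $g=0$ all terms are positive. The first evaluation shows that their total is finite in each degree, which justifies the rearrangements for every $g$.

*First evaluation.* Since $G/B$ is proper, the $B$-reduction defined by $\xi$ extends to $\hat X\setminus\Sigma$ for some finite $\Sigma\subset E$. Its $T$-torsor is trivialized off $E$. So it is the torsor $\mathcal T_\beta$ with
$$\mathcal L_\alpha=\mathcal O\big(-(\beta,\alpha^\vee)E\big)$$
for a unique $\beta\in\Lambda$. Conversely, a $U_{\mathcal T_\beta}$-torsor on $\hat X\setminus\Sigma$ determines a pair $(\xi,\hat{\mathcal E})$. We may therefore sum over these torsors, for each $\beta$, and let $\Sigma$ increase.

For every integer $b$ we have $H^2(\mathcal O(-bE))=0$ and $\chi(\mathcal O(-bE))=1-b(b+1)/2$. The bundle $\operatorname{ad}\hat{\mathcal E}$ has a filtration whose graded pieces are the line bundles of its weights, multiplied at each $p\in\Sigma$ by the ideals $I_l$ of the local torsor $\xi_p$. Using (1.1), we obtain
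$$\hat c=\frac{(\beta,\beta)}2+\sum_p\deg(p)\,c(\xi_p),\qquad s^{(\beta,\beta)/2}\,\mathbb L^{\dim U-\sum_{\alpha>0}\chi(\mathcal L_\alpha)}=w(\beta).$$

It remains to identify the character. Put $\nu=\beta+\gamma_D+\rho$. The form $\pi^*(g_j\,dx\,dy)$, viewed as a meromorphic section of $K_{\hat X}\otimes\mathcal L_{\alpha_j}^{-1}$ along $E$, has divisor $(D'+\nu E,\alpha_j^\vee)$.

Suppose that $\nu$ is dominant, so that these sections are regular. The trace maps of Grothendieck duality are compatible with $\pi$. Hence, for $e\in H^1(\hat X\setminus\Sigma,\mathcal L_{\alpha_j})$,
$$\operatorname{Res}_o(e\,g_j\,dx\,dy)=\sum_{p\in\Sigma}\operatorname{Tr}_{k(p)/k}\operatorname{Res}_p\big(e\,\pi^*(g_j\,dx\,dy)\big).$$
Thus $\psi_g$ is the product of the local characters attached to $D'+\nu E$.

Suppose instead that $(\nu,\alpha_j^\vee)<0$ for some $j$. Then $\mathcal L_{\alpha_j}=\mathcal O(bE)$ with $b\ge\operatorname{mult}(g_j)+2$. Choose a monomial $x^ly^{l'}$ occurring in the leading form of $g_j$. The function $x^{-l-1}y^{-l'-1}$ is a section of $\mathcal O(bE)$ on the overlap of the two charts of the blowup. Its class in $R^1\pi_*\mathcal O(bE)$ lifts to $H^1(\hat X,\mathcal O(bE))$, because $H^2(X,\mathcal O)=0$. Its residue against $g_j$ is nonzero, so this $\beta$ contributes nothing by Lemma 2.3.

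Lemma 2.3 now gives
$$\Xi(g)=\sum_{\nu\in\Lambda_+}w(\nu-\gamma_D-\rho)\prod_p\mathsf{Wh}_p(D'+\nu E),\qquad\Xi(0)=\Theta\prod_p\mathsf{Wh}_{\infty,p}.\tag{2.3}$$
The products converge, since the factor at $p$ is $1+O(q^{\deg p/2h})$.

*Second evaluation.* Fix $\xi$. The induced $G$-torsor extends to a torsor $\mathcal E$ on $X$, and
$$\chi(\pi^*\operatorname{ad}\mathcal E)=\chi(\operatorname{ad}\mathcal E)=\dim G-2h\,c(\xi).$$
By Lang's theorem and Hensel's lemma, $\mathcal E$ is trivial on $\operatorname{Spec}\mathcal O$. By formal gluing, the choices of $\hat{\mathcal E}$ correspond to the extensions of the trivial torsor from $S^\circ$ to the blowup of $\operatorname{Spec}\mathcal O$.

The difference $\hat c-c(\xi)$ depends only on this local extension. Indeed, both adjoint bundles contain $\pi^*\operatorname{ad}\mathcal E\,(-lE)$ for large $l$, with quotients supported on $E$. So the sum over $\hat{\mathcal E}$ contributes a factor $\Omega(q)$ independent of $\xi$ and $g$.

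Lemma 2.3, applied to $X$ with $\Sigma=\{o\}$, gives $\Xi(g)=\Omega\,\mathsf{Wh}(D)$ and $\Xi(0)=\Omega\,\mathsf{Wh}_\infty$. Dividing and using (2.3) proves the proposition. ∎

## 3. Macdonald polynomials

This section collects the facts that replace skein theory. The main ones are due to Cherednik; see [C1, Chapter 3] and the summary in [CD, §1].

### 3.1 Recap of Macdonald theory

Treat $\mathbb L$ as a variable. Let $\mathbb K=\mathbb Q[\mathbb L^{\pm1/2}]((q^{1/r}))$, with $r$ sufficiently divisible, and let $V=\mathbb K[\Lambda]^W$, where $W$ is the Weyl group. We use the parameters
$$q_\alpha=q^{(\alpha,\alpha)/2},\qquad t_\alpha=q_\alpha/\mathbb L,$$
and the shorthand $q^{(\eta,\rho_t)}=q^{(\eta,\rho)}\mathbb L^{-(\eta,\rho^\vee)}$. For $F\in V$, let $F(\lambda)$ be the result of substituting $e^\eta\mapsto q^{-(\eta,\lambda+\rho_t)}$. Put $\langle F\rangle=F(0)$.

The Macdonald polynomials $P_\lambda=e^\lambda+(\text{lower terms})$ are orthogonal for
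$$\langle\!\langle F,F'\rangle\!\rangle=\frac1{|W|}\,\mathrm{CT}\Big(F\,\overline{F'}\prod_{\alpha\in R}\frac{(e^\alpha;q_\alpha)}{(t_\alpha e^\alpha;q_\alpha)}\Big),\qquad\overline{e^\eta}=e^{-\eta}.$$
Weyl characters are orthonormal modulo $q$. So the Gram–Schmidt process shows that $P_\lambda$ has coefficients in $\mathbb Q[\mathbb L^{-1}][[q]]$. At $\mathbb L=1$ it is the Weyl character.

With $z_\alpha=q^{(\alpha,\nu+\rho_t)}$, put
$$H_\nu=\prod_{\alpha>0}\frac{(z_\alpha;q_\alpha)}{(t_\alpha z_\alpha;q_\alpha)},\qquad\Delta_\nu=H_\nu\prod_{\alpha>0}\frac{(\mathbb Lz_\alpha;q_\alpha)}{(q_\alpha z_\alpha;q_\alpha)}.$$
The evaluation, norm and duality formulas are
$$\langle P_\nu\rangle=q^{-(\nu,\rho_t)}\frac{H_\nu}{H_0},\qquad\langle\!\langle P_\nu,P_\nu\rangle\!\rangle=\frac{H_\nu^2}{\Delta_\nu},\qquad\frac{P_\lambda(\nu)}{\langle P_\lambda\rangle}=\frac{P_\nu(\lambda)}{\langle P_\nu\rangle}.\tag{3.1}$$
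By duality, $\{P_\nu,F\}=\langle P_\nu\rangle F(\nu)$ defines a symmetric bilinear form on $V$. It is nondegenerate, also at $\mathbb L=1$, because the evaluation points are Zariski dense.

Let $\Psi^d$ be the ring endomorphism that raises $q^{1/r}$, $\mathbb L^{1/2}$ and every $e^\eta$ to the $d$-th power. It commutes with $F\mapsto F(\nu)$. The zeta function of $\mathbb P^1_k$ gives, at $\mathbb L=|k|$,
$$\prod_{p\in\mathbb P^1_k}\Psi^{\deg p}H_\nu=\Delta_\nu.\tag{3.2}$$

### 3.2 Torus operators

Define the framing operator by
$$\tau P_\lambda=\theta_\lambda P_\lambda,\qquad\theta_\lambda=q^{-(\lambda,\lambda)/2-(\lambda,\rho_t)}.$$
A star will denote the adjoint with respect to $\{\,,\}$.

**Lemma 3.1.** *For $f\in V$ and coprime $m,n\ge0$, there are operators $f_{m,n}$ on $V$ such that*
$$f_{1,0}=\text{multiplication by }f,\qquad\tau f_{m,n}\tau^{-1}=f_{m,m+n},\qquad f_{m,n}^*=f_{n,m}.$$
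*These properties determine the operators, also after setting $\mathbb L=1$.*

*Proof.* Take the double affine Hecke algebra with parameters $q^{-1},t_\alpha^{-1}$. It has automorphisms $\tau_\pm$ and an anti-involution $\phi$, all fixing the generators of the finite Hecke algebra. They satisfy
$$\phi\tau_\pm\phi=\tau_\mp,\qquad\tau_+(X_\eta)=X_\eta,\qquad\tau_+\tau_-^{-1}\tau_+(X_\eta)=Y_\eta^{-1}=\phi(X_\eta).$$
Elements commuting with the finite Hecke algebra act on $V$. On these elements, $\phi$ induces the adjoint and $\tau_-^{-1}$ induces conjugation by $\tau$ [C1, §§3.2–3.3].

Put $f_{1,0}=f(X)$, $f_{0,1}=\phi(f_{1,0})$ and $f_{1,1}=\tau_-^{-1}(f_{1,0})$. The relations give $\phi(f_{1,1})=f_{1,1}$. Every positive coprime pair arises from $(1,1)$ by a unique sequence of the moves $(m,n)\mapsto(m,m+n)$ and $(m,n)\mapsto(m+n,n)$. Define $f_{m,n}$ by applying $\tau_-^{-1}$ for the first move and $\tau_+^{-1}$ for the second. The three properties follow, and Euclid's algorithm gives uniqueness. ∎

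Since $F_{1,1}$ is self-adjoint and $\tau1=1$, we have
$$\langle\tau(FF')\rangle=\{1,F_{1,1}\tau F'\}=\{\tau F,\tau F'\}.\tag{3.3}$$

### 3.3 Hopf link and lowest degree terms

We normalize the invariant of the Hopf link as
$$\mathsf S(\lambda,\mu)=H_0\,q^{(\lambda,\mu)+(\lambda+\mu,\rho_t)}\{P_\lambda,P_\mu\}=H_\lambda\,q^{(\mu,\lambda+\rho_t)}P_\mu(\lambda).\tag{3.4}$$
It is symmetric, and $\mathsf S(\lambda,0)=H_\lambda$.

Let $d(\lambda)=\min_j(\lambda,\alpha_j^\vee)$, and call $\max(d(\lambda),d(\mu))$ the *depth* of the pair $(\lambda,\mu)$. The element $e^{-\mu}P_\mu$ is a polynomial in the $e^{-\alpha_j}$ with constant term $1$. Its coefficients have no poles in $q$. So (3.4) and symmetry give, for a pair of depth $d$,
$$\mathsf S(\lambda,\mu)\equiv1\pmod{q^{d+1}}.\tag{3.5}$$

## 4. Algebraic links

We now define $\mathsf J$. For knots over $\mathbb C$ this is the construction of [CD], without division by the unknot. We phrase it using toric blowups so that it applies in every characteristic.

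### 4.1 Description of the invariants

Fix coordinates, with axes $L_x=\{x=0\}$ and $L_y=\{y=0\}$. Repeatedly blow up crossings of the total transform of the axes. For each positive coprime pair $(m,n)$, this produces an exceptional curve $E_{m,n}$ on which $x$ and $y$ vanish to orders $m$ and $n$.

Let $D$ contain neither axis. The proper transform of $C_i$ meets exactly one $E_{m,n}$ away from the crossings, namely the one with $(C_i\cdot L_x):(C_i\cdot L_y)=m:n$. At each such closed point $p$, let $D_p$ be the germ of the proper transform of $D$. Choose coordinates $(x_p,y_p)$ over $k(p)$ with $E_{m,n}=\{x_p=0\}$.

We define operators $\mathsf O$ and elements $F\in V$ recursively by
$$\mathsf O_D=\prod_{(m,n)}\Big(\prod_{p\in E_{m,n}}\Psi^{\deg p}F_{D_p}\Big)_{m,n},\qquad F_{D+\mu L_y}=\mathsf O_DP_\mu.\tag{4.1}$$
The slopes $n/m$ increase from left to right, and $\mathsf O_\emptyset=1$.

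When $D_p$ is a single smooth branch transverse to $x_p=0$, we take $y_p$ to be its equation. The recursion then terminates, by embedded resolution. We call the resulting system of coordinates a *presentation*. Its *numerical data* is the tree of pairs $(m,n)$, degrees and colors occurring in (4.1).

For any colored curve $D$, choose coordinates in which $L_x$ is not a component, and put
$$\mathsf J_{\check{\mathfrak g}}(D)=\langle F_D\rangle.$$
Over a finite field, the theorems hold for every presentation. Over $\mathbb C$ we use the Puiseux coordinates $x=x_p^m$, $y=x_p^n(b+y_p)$, with $b\in\mathbb C^*$, until the last step.

**Lemma 4.1.** *Over $\mathbb C$, the value of $\mathsf J_{\check{\mathfrak g}}(D)$ at $\mathbb L=1$ is $\mathrm{RT}_{\check{\mathfrak g}}(\mathcal L_C,\vec\mu)$ up to a power of $q$.*

In type A, compare Morton–Samuelson [MS].

*Proof.* The representation category of the quantum group is semisimple. So a colored framed link in a solid torus has a class in the representation ring, which is $V$ at $\mathbb L=1$. Embedding the solid torus in $S^3$ gives $\langle\,\rangle$, and the full twist gives $\tau$. By (3.3), placing two links along the components of the positive Hopf link gives $\{\,,\}$.

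Take the solid torus around $L_y\cap S^3$. Consider the operator that adds, near its boundary, the curve $(e^{im\omega},e^{in\omega})$, framed along the torus and decorated by $f$. These operators have the three properties of Lemma 3.1, by isotopy. Hence they are the operators $f_{m,n}$. Now (4.1) is the description of the link as an iterated satellite in [EN, Appendix to Chapter I] and [Ma, §4.1]. Changing the framing contributes a power of $q$. ∎

### 4.2 Blowup analysis

Let $D\ne\emptyset$ contain neither axis, and blow up the origin, so that $E=E_{1,1}$. Denote by $0$ the point of $E$ on the proper transform of $L_y$, with coordinates $(x,y/x)$. Denote by $\infty$ the point on the proper transform of $L_x$, with coordinates $(x/y,y)$.

The germs $D_p$ of $D'$, including $D_0$ and $D_\infty$, inherit presentations with fewer blowups. Put
$$\Phi=\prod_{p\in E\setminus\{0,\infty\}}\Psi^{\deg p}F_{D_p}.$$

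**Proposition 4.2.** *For all dominant $\lambda,\mu$,*
$$\theta_\lambda\theta_\mu\,\{P_\lambda,\mathsf O_DP_\mu\}=\big\langle\tau\big(\mathsf O_{D_\infty}^*P_\lambda\cdot\Phi\cdot\mathsf O_{D_0}P_\mu\big)\big\rangle.$$

*Proof.* If $n>m$, the curve $E_{m,n}$ has label $(m,n-m)$ in the coordinates at $0$. If $m>n$, it has label $(m-n,n)$ in the coordinates at $\infty$. Lemma 3.1 therefore gives
$$\mathsf O_D=\big(\tau\,\mathsf O_{D_\infty}^*\tau^{-1}\big)^*\circ\tau\,\Phi\,\mathsf O_{D_0}\tau^{-1}.\tag{4.2}$$
Apply this to $P_\mu$, pair with $P_\lambda$, and use (3.3). ∎

## 5. Blowup identity for links

The counterpart of Proposition 2.2 is a discrete form of Cherednik's Macdonald–Mehta identity. We derive it from the constant term form in [C2].

**Proposition 5.1.** *For $F\in V$ and $\gamma\in\Lambda_+$,*
$$\sum_{\nu\in\Lambda_+}w(\nu-\gamma-\rho)\,\Delta_\nu\,q^{(\nu,\gamma)}F(\nu)=\Theta\,H_0\,\theta_\gamma^{-1}\langle\tau F\rangle.$$

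*Proof.* Put
$$\mathsf g(\eta)=q^{(\eta,\eta)/2-(\eta,\rho_t)}=w(\eta-\rho)/w(-\rho).$$
We have $\mathsf g(\nu-\gamma)q^{(\nu,\gamma)}=\theta_\gamma^{-1}\mathsf g(\nu)$, so we may assume that $\gamma=0$. By linearity we may assume that $F=P_\lambda$.

Let $\vartheta=\sum_{\eta\in\Lambda}q^{(\eta,\eta)/2}e^\eta$. Theorems 1.1 and 1.2 of [C2] give
$$\langle\!\langle\vartheta,P_\nu\rangle\!\rangle=H_0\,\theta_\nu^{-1}\langle P_\nu\rangle.$$
Together with orthogonality and (3.1), this yields
$$H_0\,\vartheta=\sum_{\nu\in\Lambda_+}\mathsf g(\nu)\,\Delta_\nu\,\frac{P_\nu}{\langle P_\nu\rangle}.$$
The $\nu$-th term has order at least $(\nu,\nu)/2$ in $q$, and involves only $e^\eta$ with $|\eta|\le|\nu|$. So we may evaluate at $\lambda$ term by term. Shifting $\eta$ by $\lambda$ gives $\vartheta(\lambda)=\theta_\lambda\sum_\eta\mathsf g(\eta)$. By duality,
$$H_0\,\theta_\lambda\langle P_\lambda\rangle\sum_{\eta\in\Lambda}\mathsf g(\eta)=\sum_{\nu\in\Lambda_+}\mathsf g(\nu)\,\Delta_\nu\,P_\lambda(\nu).$$
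Multiplying by $w(-\rho)$ finishes the proof. ∎

## 6. Proof of main theorems

In Sections 6.1–6.3 the field $k$ is finite, and elements of $\mathbb K$ are specialized at $\mathbb L=|k|$.

### 6.1 The node

**Proposition 6.1.** *For all dominant $\lambda,\mu$, we have $\overline{\mathsf{Wh}}(\lambda L_x+\mu L_y)=\mathsf S(\lambda,\mu)$.*

*Proof.* Write $A_k(\lambda,\mu)$ for the left side. Proposition 2.2 reads
$$\Theta A_k(\lambda,\mu)=\sum_{\nu\in\Lambda_+}w(\nu-\lambda-\mu-\rho)\,A_k(\lambda,\nu)\,A_k(\nu,\mu)\prod_{p\ne0,\infty}A_{k(p)}(\nu,0)\big|_{q\mapsto q^{\deg p}}.\tag{6.1}$$
The series $\mathsf S$ satisfies the same equation. Indeed, put $\gamma=\lambda+\mu$. By (3.2) and (3.4), the right side for $\mathsf S$ is
$$q^{(\gamma,\rho_t)}\sum_\nu w(\nu-\gamma-\rho)\,\Delta_\nu\,q^{(\nu,\gamma)}(P_\lambda P_\mu)(\nu).$$
This equals $\Theta\,\mathsf S(\lambda,\mu)$ by Proposition 5.1, by (3.3), and because $\theta_\lambda\theta_\mu\theta_\gamma^{-1}=q^{(\lambda,\mu)}$.

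Suppose that the two solutions differ. Let $n$ be the least exponent of $q$ at which they differ, over all finite fields and all $\lambda,\mu$. Both have constant term $1$, so $n>0$. Fix a field where this exponent occurs, and let $\delta(\lambda,\mu)$ be the coefficient of $q^n$ in $A_k-\mathsf S$.

Compare the coefficients of $q^n$ in the two copies of (6.1). Terms with $\nu\ne\lambda+\mu+\rho$ carry a positive power of $q$, so they agree. The factors at points of degree at least two also agree to this order. Hence
$$\delta(\lambda,\mu)=\delta(\lambda,\nu)+\delta(\nu,\mu)+(\mathbb L-1)\,\delta(\nu,0),\qquad\nu=\lambda+\mu+\rho.$$
Each pair on the right has greater depth than $(\lambda,\mu)$.

On the other hand, $\delta$ vanishes on all pairs of sufficiently large depth. For such a pair every $g_j$ vanishes to high order. By Lemma 2.1, $\psi_g(\xi)=1$ whenever $c(\xi)\le n$, so $A_k=1$ through order $n$. The same holds for $\mathsf S$ by (3.5). Descending induction on the depth gives $\delta=0$, a contradiction. ∎

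### 6.2 Inductive step

For a smooth curve $L$ not contained in $D$, write $D\cdot L=\sum_i(C_i\cdot L)\mu_i$.

**Proposition 6.2.** *Let $D$ contain neither axis, and fix a presentation. There is a monomial $M$, depending only on the numerical data, such that for all dominant $\lambda,\mu$,*
$$\overline{\mathsf{Wh}}(D+\lambda L_x+\mu L_y)=M\,H_0\,q^{(\lambda,\mu)+(\lambda,\,D\cdot L_x+\rho_t)+(\mu,\,D\cdot L_y+\rho_t)}\,\{P_\lambda,\mathsf O_DP_\mu\}.$$

*Proof.* We induct on the number of blowups in the presentation, over all finite fields at once. The case $D=\emptyset$ is Proposition 6.1.

Otherwise, apply Proposition 2.2 to $D+\lambda L_x+\mu L_y$, whose multiplicity is $\gamma=\gamma_D+\lambda+\mu$. The blowup lowers both $D\cdot L_x$ and $D\cdot L_y$ by $\gamma_D$. We compute the local factors from the inductive hypothesis, using
$$H_0\,q^{(\nu,\rho_t)}\{P_\nu,F\}=H_\nu F(\nu).$$
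Up to monomials independent of $\lambda,\mu,\nu$, they are
$$\begin{aligned}
p=0:&\qquad H_\nu\,q^{(\nu,\,\mu+D_0\cdot E)}\,q^{(\mu,\,D\cdot L_y-\gamma_D+\rho_t)}\,(\mathsf O_{D_0}P_\mu)(\nu),\\
p=\infty:&\qquad H_\nu\,q^{(\nu,\,\lambda+D_\infty\cdot E)}\,q^{(\lambda,\,D\cdot L_x-\gamma_D+\rho_t)}\,(\mathsf O^*_{D_\infty}P_\lambda)(\nu),\\
p\neq0,\infty:&\qquad\Psi^{\deg p}\big(H_\nu\,q^{(\nu,\,D_p\cdot E)}F_{D_p}(\nu)\big).
\end{aligned}$$
The omitted monomial is $1$ at points not on $D'$.

In the product over $p$, the factors $H_\nu$ give $\Delta_\nu$ by (3.2). The powers of $q$ involving $\nu$ give $q^{(\nu,\gamma)}$, because $\sum_p\deg(p)\,D_p\cdot E=\gamma_D$. So Proposition 5.1 evaluates the sum over $\nu$. By Proposition 4.2, the resulting value of $\overline{\mathsf{Wh}}(D+\lambda L_x+\mu L_y)$ is, up to the omitted monomials,
$$H_0\,\theta_\gamma^{-1}\theta_\lambda\theta_\mu\;q^{(\lambda,\,D\cdot L_x-\gamma_D+\rho_t)+(\mu,\,D\cdot L_y-\gamma_D+\rho_t)}\,\{P_\lambda,\mathsf O_DP_\mu\}.$$
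The claim follows from $\theta_\gamma^{-1}\theta_\lambda\theta_\mu=\theta_{\gamma_D}^{-1}\,q^{(\lambda,\mu)+(\lambda+\mu,\gamma_D)}$. ∎

Taking $\lambda=0$, we obtain for every colored curve
$$\mathsf{Wh}(D)\doteq\mathsf J_{\check{\mathfrak g}}(D)\,H_0\,\mathsf{Wh}_\infty,\qquad\mathsf{Wh}(\emptyset)=H_0\,\mathsf{Wh}_\infty.\tag{6.2}$$
This proves Theorem 1.2 over finite fields.

### 6.3 Nested Hilbert schemes

Let $G=PGL_N$, so that $h=N$. For arbitrary $g_1,\dots,g_{N-1}\in\mathcal O$, possibly zero, let $\mathsf Z_N(g)$ be the series counting tuples of ideals with $g_jI_{j+1}\subset I_j$, weighted by $t$ to the total colength.

**Lemma 6.3.** *With $q=\mathbb Lt$, we have $\mathsf Z_N(g)/\mathsf Z_N(0)=\overline{\mathsf{Wh}}(D)$.*

*Proof.* On $X=\mathbb P^2$, consider filtered sheaves
$$\mathcal F=\mathcal F_1\supset\dots\supset\mathcal F_{N+1}=0$$
with identifications of the $\mathcal F_j/\mathcal F_{j+1}$ with ideal sheaves $I_j$ cosupported at $o$. Let $n_j$ be the colength of $I_j$. Restriction to $X\setminus o$ gives a $U$-torsor $\xi$. We number the simple roots so that $\xi_j$ is the class of the extension $\mathcal F_j/\mathcal F_{j+2}$. We count these objects in two ways, with weight $\psi_g(\xi)s^{\sum n_j}/|\operatorname{Aut}|$.

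First fix $\xi$, and let $\mathcal E$ be the rank $N$ vector bundle on $X$ extending it. Riemann–Roch for $\mathcal End(\mathcal E)/\mathcal O$ gives $c(\xi)=c_2(\mathcal E)$. The sheaf $\mathcal F$ is an arbitrary subsheaf of $\mathcal E$ with finite quotient at $o$, and $\sum n_j=c(\xi)+\dim\mathcal E/\mathcal F$. By Lemma 2.3, the count is the sum (2.1) times a series independent of $g$.

Next fix the ideals, and construct $\mathcal F_j$ as an extension of $I_j$ by $\mathcal F_{j+1}$. Serre duality gives $\operatorname{Ext}^2(I_j,I_l)=0$ for all $j,l$. In particular,
$$\operatorname{Ext}^1(I_j,\mathcal F_{j+1})\to\operatorname{Ext}^1(I_j,I_{j+1})$$
is onto. So the $j$-th step contributes $\mathbb L^{-\chi(I_j,\mathcal F_{j+1})}$ if the functional $\operatorname{Res}(g_j\,\cdot)$ vanishes on $\operatorname{Ext}^1(I_j,I_{j+1})$, and contributes zero otherwise.

To decide when it vanishes, we compute the image of this Ext group in the $\mathcal O$-module $\mathfrak n=H^1(S^\circ,\mathcal O)$. The global Ext group surjects onto the local one, since $H^2(\mathcal Hom(I_j,I_{j+1}))=0$. Locally,
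$$\operatorname{Ext}^1_{\mathcal O}(I_j,\mathcal O)=\operatorname{Ann}_{\mathfrak n}(I_j),$$
and $\operatorname{Ext}^1_{\mathcal O}(I_j,-)$ is right exact because $I_j$ has projective dimension at most one. The image is therefore $I_{j+1}\operatorname{Ann}_{\mathfrak n}(I_j)$. By Matlis duality, the functional vanishes on it exactly when $g_jI_{j+1}\subset I_j$.

Finally, $-\chi(I_j,I_l)=n_j+n_l-1$ and $\mathbb L^{N-1}s=t$. So the count equals $\mathbb L^{-\binom N2}\mathsf Z_N(g)$. Dividing by the case $g=0$ proves the lemma. ∎

The cell decomposition of the punctual Hilbert scheme of the plane [ES] gives $\mathsf Z_N(0)=(t;q)^{-N}$. In type $A_{N-1}$ the product $H_0$ telescopes to $\prod_{j=2}^N(t;q)/(t^j;q)$. Together with (6.2) and Lemma 6.3, this proves Theorem 1.1 over finite fields.

### 6.4 Complex curves

We use the following theorem of Katz [Kz]. Take an integral combination of varieties over a finitely generated subring of $\mathbb C$. If its point count vanishes under every homomorphism from that ring to a finite field, then its Hodge–Deligne polynomial vanishes.

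Fix a power of $q$. The corresponding coefficients of our geometric series depend only on finite jets of the $f_i$. We may therefore truncate the Puiseux series at a high order, without changing these coefficients or the numerical data. The curve and its presentation are then defined over a finitely generated ring. After we invert finitely many elements, every specialization to a finite field has the same numerical data.

After clearing denominators, each coefficient of (6.2) or of Theorem 1.1 is an identity of point counts of the form $A+\mathbb L^{1/2}A'=0$. Here $A$ and $A'$ are integral combinations of varieties. Apply Katz's theorem to $A^2-\mathbb LA'^2$. The Hodge–Deligne polynomial of $\mathbb A^1$ is not a square, so those of $A$ and $A'$ both vanish. This proves (6.2) and Theorem 1.1 over $\mathbb C$.

Now specialize to Euler characteristics. The only point of $U(\mathfrak n)$ fixed by $\rho(\mathbb C^*)$ is the identity. Hence $\mathsf{Wh}_\infty$ becomes $1$, and $\chi_{\rm top}(\mathcal X_n^0)=0$ for $n>0$. Also, $H_0$ becomes $\prod_{\alpha>0}(1-q^{(\alpha,\rho)})$. The second formula of Theorem 1.2 follows from (6.2) and Lemma 4.1. ∎

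### 6.5 Proof of Corollary 1.3

We now use the notation of [Mac, Chapter VI], where $P_\lambda$ is a symmetric function and
$$n(\lambda)=\sum_j(j-1)\lambda_j,\qquad c_\lambda=\prod_{\square}(1-q^{a}t^{l+1}),\qquad c'_\lambda=\prod_\square(1-q^{a+1}t^{l}).$$
Here $a,l$ are the arm and leg of a box, and $a',l'$ will be its coarm and coleg. Write $F[\lambda]$ for the value of $F$ at $x_j=q^{-\lambda_j}t^{j-1}$, $j\ge1$.

We need the stabilization theorem of [SV] and [GN, §2]. For homogeneous $f$ and $m\ge1$, there is an operator of degree $m\deg f$ on symmetric functions which, on each graded piece, induces $f_{m,n}$ for every $N$ up to a monomial. Consequently each $F_{D_p}$ is induced, up to a monomial, by a homogeneous symmetric function $F_p^\infty$ of degree $|D_p\cdot E|$.

Choose $L_x$ transverse to every branch. Put $F^\infty=\prod_{p\in E}F_p^\infty$, which has degree $|\gamma|$. Define
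$$\mathsf P(D;q,t,\mathsf a)=\mathrm{ev}_{\mathsf a}(\tau_\infty F^\infty),\qquad\tau_\infty P_\kappa=t^{n(\kappa)}q^{-n(\kappa')}P_\kappa,$$
where $\mathrm{ev}_{\mathsf a}$ sends the $j$-th power sum to $(1-\mathsf a^j)/(1-t^j)$. By (4.2), this specializes to $\mathsf J_{\mathfrak{sl}_N}(D)$ at $\mathsf a=t^N$, up to a monomial.

*The fixed locus.* Let $B_j=\sum_i\mu_i^{(j)}C_i'+\lambda_jE$. Up to twists, the weight spaces of a fixed pair are stable pairs on the blown-up surface with supports $B_j$. By the duality of [PT, Appendix B], they correspond to subsheaves $J_j\subset\mathcal O(B_j)$ of finite colength that contain the structure sheaf. Multiplication by the fiber coordinate dualizes to inclusions $J_{j+1}\subset J_j$.

Thus $\mathcal P_{\lambda,n}$ parametrizes such chains with quotients supported on $E$. By [Ma, §2.5], their total colength is $n-e(\lambda)-n(\lambda)$. As in Section 6.4, we may count them over finite fields. The count is then a product of local series $\mathsf Z_\infty(D_p+\lambda E)$ over $p\in E$.

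*The local series.* Let $B$ be a colored germ whose colors have at most $\ell$ parts. Putting $J_j=I_j(B_j)$ identifies the tuples counted by $\mathsf Z_N(B)$ with chains $J_1\supset\dots\supset J_N$. If the total colength is less than $N-\ell$, then $J_{\ell+1}=\mathcal O$. The chain then splits into a chain counted by $\mathsf Z_\infty(B)$ and a tail independent of $B$. Hence
$$\mathsf Z_\infty(B)=\lim_{N\to\infty}\mathsf Z_N(B)/\mathsf Z_N(\emptyset).$$
Lemma 6.3 and Proposition 6.2 now give
$$\mathsf Z_\infty(\lambda E)=t^{-n(\lambda)}P_\lambda[\emptyset]=\frac1{c_\lambda},\qquad \frac{\mathsf Z_\infty(D_p+\lambda E)}{\mathsf Z_\infty(\lambda E)}\doteq q^{\sum_j\lambda_j(D_p\cdot E)_j}\,F_p^\infty[\lambda].$$
For each $N$, the monomial in the second formula is independent of $\lambda$. It is also independent of $N$ for large $N$, as one sees by comparing lowest terms at any $\lambda$ with $F_p^\infty[\lambda]\ne0$. Such a $\lambda$ exists because $F_p^\infty\neq0$.

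*The sum over $\lambda$.* The Euler product of $1/c_\lambda$ over $E$ is $1/(c_\lambda c'_\lambda)$. So, up to a monomial, the left side of Corollary 1.3 is
$$\sum_\lambda(qQ)^{|\lambda|}\,\frac{q^{n(\lambda')}}{c'_\lambda}\,P_\lambda[\emptyset]\,F^\infty[\lambda].$$
By linearity it suffices to evaluate this with $F^\infty$ replaced by $P_\kappa$, where $|\kappa|=|\gamma|$. Duality, the specialization formula and the Cauchy identity [Mac, VI (6.6), (6.17), (4.13)] give
$$P_\lambda[\emptyset]P_\kappa[\lambda]=P_\kappa[\emptyset]P_\lambda[\kappa],\qquad \mathrm{ev}_{\mathsf a}P_\kappa=\frac1{c_\kappa}\prod_\square(t^{l'}-\mathsf aq^{a'}),$$
$$\sum_\lambda\frac{q^{n(\lambda')}}{c'_\lambda}P_\lambda(x)=\prod_j(-x_j;q).$$
The sum is therefore
$$\frac{t^{n(\kappa)}}{c_\kappa}\prod_{j\geq1}(-Qq^{1-\kappa_j}t^{j-1};q)=\frac{t^{n(\kappa)}}{c_\kappa}\prod_{\square\in\kappa}(1+Qq^{-a'}t^{l'})\prod_{i\ge1,\ j\ge0}(1+Qq^it^j).$$
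The factor in front of the infinite product on the right equals $Q^{|\kappa|}\,\mathrm{ev}_{-1/Q}(\tau_\infty P_\kappa)$. This proves the corollary. ∎
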